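\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\T}{\mathbf T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\rb}{\overline\rho}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
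\newcommand{\Xt}{X_{\mathrm{tri}}}
\newcommand{\Rl}{R_{\mathrm{loc}}}

\begin{document}
\title{Automorphy lifting over CM fields at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $F$ be a totally real or CM field and $p$ any prime. We prove that an $n$-dimensional $p$-adic representation of $G_F$ which is de Rham with distinct Hodge--Tate weights is automorphic as soon as its reduction is, under a condition on the residual image that does not include adequacy. Neither potential automorphy nor self-duality is assumed. The prime may be $2$, it may divide $n$, and $F$ may contain $\zeta_p$. We also obtain local-global compatibility, monodromy included, at all finite places. Without residual automorphy we obtain potential automorphy.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The results}
Dieulefait \cite{Die} proves that a two-dimensional regular de Rham representation of a totally real field is modular if it is residually modular and potentially modular, for $p\ge7$ and large residual image. We remove potential modularity and the bound on $p$, and we allow any dimension and any CM field.

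Fix $\iota\colon\Qbar_p\simeq\mathbf C$. A representation is \emph{automorphic} if it is $r_\iota(\Pi)$ for a regular algebraic cuspidal $\Pi$ on $\GL_n$, and a residual representation is automorphic if it has an automorphic lift. One calls $\rb$ \emph{decomposed generic} if there is a prime $l\ne p$, split completely in $F$, such that for all $v\mid l$ the representation $\rb$ is unramified at $v$ and the eigenvalues $\alpha_i$ of $\rb(\mathrm{Frob}_v)$ satisfy $\alpha_i/\alpha_j\neq l$ for $i\ne j$. We call a matrix \emph{regular} if its eigenvalues are distinct.

\begin{thm}\label{thm:main}
Let $p$ be any prime, $n\ge2$, and $F$ a totally real or CM field. Let $\rho\colon G_F\to\GL_n(\Qbar_p)$ be continuous and unramified almost everywhere. Assume:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item at each $v\mid p$, $\rho$ is de Rham, with distinct Hodge--Tate weights at each embedding;
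\item $\rb$ is decomposed generic, and $\rb(G_{F(\zeta_p)})$ is absolutely irreducible and is generated by its regular elements;
\item $\rb$ is automorphic.
\end{enumerate}
Then $\rho\simeq r_\iota(\Pi)$ is automorphic. Moreover $\mathrm{WD}(\rho|_{G_{F_v}})^{F\text{-}\mathrm{ss}}\simeq\iota^{-1}\mathrm{rec}^T(\Pi_v)$ at every finite place $v$.
\end{thm}

\begin{thm}\label{thm:pot}
Under \textup{(1)} and \textup{(2)} alone, $\rho$ becomes automorphic over a finite CM extension of $F$, and over a finite totally real extension if $F$ is totally real.
\end{thm}

\begin{cor}\label{cor:two}
Let $n=2$, let $\rho$ satisfy \textup{(1)}, and let $\rb$ have non-soluble image. Suppose that $F/\Q$ is Galois, or that $F$ is totally real, $p>2$ and $\rb$ is totally odd. Then $\rho$ is potentially automorphic, and it is automorphic if $\rb$ is. If $F$ is totally real, $\rho$ is totally odd.
\end{cor}

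\begin{rem}[On the hypotheses]
(a) The automorphic lift in (3) may have any weight and any level, and nothing relates it to $\rho$ locally.

(b) Hypothesis (2) asks for no vanishing of $H^1$ of the image in the adjoint representation. The regular elements need only generate the group, not span $M_n$.

(c) The last assertion of Theorem~\ref{thm:main} proves \cite[Conjecture 1.1.2]{AHTW} for every $(\Pi,\iota)$ whose residual representation satisfies (2).
\end{rem}

\subsection{The idea}
Patching attaches an integer, an Euler characteristic, to each family of components of the local deformation rings. It is non-zero for some family through the given automorphic lift. We show that non-vanishing spreads along crystalline families and along trianguline families. After a local base change, such families join every component to an ordinary one. The main step is a construction of paths on the Fargues--Fontaine curve. We build them without any Galois action, and make them equivariant afterwards by the density of $\Qbar_p$ in $B_{\mathrm{dR}}^+$. On the ordinary component we can change the monodromy away from $p$.

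Small primes cause two further problems. First, Taylor--Wiles primes may fail to kill the residual dual Selmer group. We use a first set of primes to enlarge the deformation space, and a second set to kill the dual Selmer group outside a locus of very large codimension. A connectedness theorem then replaces smoothness. Second, when $\zeta_p\in F$ the usual auxiliary place making the level neat is not available. We work at non-neat level and show by Smith theory that the torsion elements do not contribute.

\subsection{Antecedents}
For totally real fields the closest results are \cite{Die,MF}; see also \cite{Tho26,Jia} for recent approaches to potential modularity and classicality. Without self-duality, lifting theorems are known in the ordinary and Fontaine--Laffaille cases \cite{ACC,MT}, in the potentially Barsotti--Tate case \cite{CN}, and on a fixed crystalline component of weight zero \cite{BCGNT}.

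The patching method is that of Calegari and Geraghty \cite{CG}, and Taylor's Ihara avoidance \cite{Tay} is used with Euler characteristics as in \cite{ACC}. Patched eigenvarieties are due to Breuil, Hellmann and Schraen \cite{BHS}, and the alternation of families with changes of refinement to Newton and Thorne \cite{NT}. Connecting local representations after base change is the idea of \cite{BLGGT}, used again in \cite{Die}; see \cite{BLL} for the case of minimal regular weight in dimension three. Connectedness combined with Taylor--Wiles primes at one-dimensional points goes back to Skinner and Wiles \cite{SW}. Non-neat level was used for $n=2$ in \cite{AKT}, and the action of Hecke operators on fixed loci is as in \cite{TV}.

\subsection{Organization}
Section~\ref{sec:inputs} lists what we quote. Sections~\ref{sec:crys} and~\ref{sec:tri} are local. Sections~\ref{sec:TW} and~\ref{sec:patch} construct the patched ring and the patched complex, Section~\ref{sec:mult} studies the multiplicities, and Section~\ref{sec:proof} concludes.

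\subsection{Conventions}
The coefficient field $E$, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$, is enlarged when needed. In particular the finitely many components that we single out are geometrically irreducible. Normalizations are those of \cite{ACC}: the cyclotomic character has weight $-1$, the lattice $V_\lambda$ corresponds to the weights $\lambda_{\tau,i}+n-i$, and $X_K$ is the locally symmetric space of $\GL_n/F$ of level $K$. For a semistable representation of a $p$-adic field with residue cardinality $q=p^f$ we put $\Phi=\varphi^f$. Hodge--Tate weights are always distinct at each embedding.

\section{Results used}\label{sec:inputs}
An imaginary CM field $F$, with a finite set of places $S=S^c$ containing those above $p$, is \emph{prepared} if two conditions hold. Every prime that ramifies in $F$ or lies below $S$ splits in an imaginary quadratic subfield of $F$. For each $p$-adic place of $F^+$ there is a second one such that the remaining $p$-adic places have total degree at least $\frac12[F^+:\Q]$.

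In (I1) and (I2) the field is prepared, the level is neat, and $\fm$ is a non-Eisenstein maximal ideal. The assertions about Hecke algebras hold modulo a nilpotent ideal whose exponent depends only on $n$ and $[F:\Q]$.
\begin{enumerate}[label=\textup{(I\arabic*)},leftmargin=3em]
\item \emph{Torsion classes} \cite{Sch}, \cite[Theorems 2.3.7, 3.1.1]{ACC}. The Hecke algebra of $R\Gamma(X_K,V_\lambda)_\fm$ carries a lift of $\rb_\fm$, unramified with the usual characteristic polynomials outside $S$. Let $v\nmid p$ have level between the Iwahori subgroup and its pro-unipotent radical. Then the characteristic polynomials on $W_{F_v}$ are those of the sum of the $n$ characters defined by the Bernstein and diamond operators. Over any imaginary CM field containing an imaginary quadratic field, every mod $p$ eigensystem has a semisimple Galois representation.
\item \emph{Compatibility at $p$} \cite[Theorem 1.4 and \S5]{Hev}, extending \cite{CN}. Let $\rb_\fm$ be decomposed generic. Take coefficients in a lattice of $V_\lambda\otimes\sigma(\tau)$, where $\tau$ is a Weil--Deligne inertial type. Then the lift, restricted to $G_{F_v}$ for $v\mid p$, factors through Kisin's flat ring of weight $\lambda$ and type $\preceq\tau$. An order in the Bernstein centre, independent of $K$, acts by the functions given by semisimple local Langlands.
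\item \emph{Characteristic zero} \cite[Theorem 2.4.10, Proposition 6.5.13]{ACC}. For non-Eisenstein $\fm$, the groups $H^i(X_K,V_\lambda)_\fm[1/p]$ lie in $l_0+1$ consecutive degrees, where $l_0=n[F^+:\Q]-1$. Their eigensystems are those of cuspidal representations of weight $\lambda$ and level $K$. Automorphy ascends and descends along soluble CM or totally real extensions over which the representation stays irreducible. Local-global compatibility holds up to semisimplification at all finite places \cite{Var}, \cite[Theorem 1.2.1]{AHTW}.
\item \emph{Local rings} \cite[\S3]{Kis}. The generic fibre of a semistable lifting ring of $G_K$ has pure dimension $n^2+[K:\Q_p]n(n-1)/2$. It is formally smooth over the stack of filtered $(\varphi,N)$-modules, and the same holds in the crystalline case with $N=0$. So crystalline generic fibres are smooth. The components of the variety $\{N\Phi=q\Phi N\}$ are indexed by the Jordan type of $N$.
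\item \emph{The curve} \cite{FF}, \cite[\S6.3]{KL}. Let $X$ be the Fargues--Fontaine curve of $\mathbf C_p^\flat$, with its point $\infty$. We use the classification of bundles on $X_E$, their cohomology, and the description of crystalline representations by modifications. The residue fields of $X$ are algebraically closed, with the value group and residue field of $\mathbf C_p$. Let $\mathsf B,\mathsf B'$ be the Banach algebras of a fundamental annulus with $\infty$ in its interior and of one of its boundary circles. The cohomology of a bundle is that of $1-\varphi$ from its sections over $\mathsf B$ to those over $\mathsf B'$. We have $\mathsf B/t^k=B^+_{\mathrm{dR}}/t^k$, and $\Qbar_p$ is dense in this ring \cite{Col}.
\item \emph{The trianguline variety} \cite{KPX}, \cite[Th\'eor\`eme 2.6]{BHS}. The cohomology of a family of $(\varphi,\Gamma)$-modules is a perfect complex in degrees $[0,2]$, compatible with base change. Consider the pairs $(x,\delta)$ of a framed lift and the parameter of a triangulation of it, with $\delta$ regular in the sense of \cite{BHS}. They form a dense Zariski open subset of their closure $\Xt$.
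\item \emph{Commutative algebra.} Let $A$ be a quotient of a complete local domain of dimension $a$ by $b$ elements. If the components of $\Spec A$ are divided into two non-empty sets, the two unions meet in dimension at least $a-b-1$ \cite[XIII.2.1]{SGA2}. Next, take a non-zero perfect complex in $l_0+1$ consecutive degrees over a regular local ring, with support of codimension at least $l_0$. It has a single cohomology group, of codimension exactly $l_0$ \cite[Lemma 6.2]{CG}.
\item \emph{Potential residual automorphy} \cite[Theorem 1.1]{Qia}. For any $p$, a semisimple $\rb$ over a CM field becomes automorphic over a finite CM extension linearly disjoint from any given finite extension. The extension can be chosen to preserve decomposed genericity, as in the deduction of \cite[Theorem 1.4]{Qia}.
\end{enumerate}

\section{Connecting crystalline representations}\label{sec:crys}
Let $K/\Q_p$ be finite. A \emph{family} is a continuous homomorphism $G_{K'}\to\GL_n(A)$, with $K'/K$ finite and $A$ a reduced affinoid algebra. After enlarging $K'$ it is congruent to $1$ modulo $p^2$. Write $x\approx y$ if $x$ and $y$ are joined by a finite chain of families over connected affinoids, all of whose fibres are crystalline of the same weights. Conjugate representations are related. So are unramified twists, since a character is $\exp\psi$ on an open subgroup and then lies in the family $\exp(s\psi)$, $|s|\le1$.

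\begin{prop}\label{prop:conn}
Let $x,y$ be crystalline with the same weights. Suppose that each has distinct Frobenius slopes, and that its Newton polygon meets the Hodge polygon only at the endpoints. Then $x\approx y$.
\end{prop}

\subsection{Admissible pairs}
After a twist the weights are $-\mu_{\tau,i}$ with $0\le\mu_{\tau,i}<k$. Put $\mathsf D=B_{\mathrm{dR}}^+/t^k$. Each point $\xi$ of $X_E$ above $\infty$ has degree one and determines an embedding $\tau\colon K\to E$. So $t^\mu$ is a diagonal matrix over $B_{\mathrm{dR}}^+\otimes E$. For an affinoid $E$-algebra $A$, $b\in\GL_n(A)$ and $h\in\GL_n(\mathsf D\hot A)$, define
\[
T_{b,h}\colon(\mathsf B\hot A)^n\to(\mathsf B'\hot A)^n\oplus(\mathsf D\hot A)^n/t^\mu,\qquad f\mapsto(f-b\varphi(f),\,h^{-1}f).
\]
Call $(b,h)$ \emph{admissible} if $T_{b,h}$ is surjective with kernel projective of rank $n$. For $A=E$, let $\cE$ be the bundle on $X_E$ defined by $b$. Then admissibility says that the modification of $\cE$ by the lattice $ht^\mu$ is a trivial bundle $V\otimes\cO_X$. Call $h$ \emph{algebraic} if it lies in $\GL_n(K'\otimes A)$ for a finite $K'/K$.

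\begin{lem}\label{lem:shrink}
Let $D$ be a finite product of Artinian quotients of local rings of $X_E$ at closed points, and let $\lambda\in D^\times$. There is a connected affinoid $\operatorname{Sp}A$ in the $s$-line, containing $0$ and $1$, such that $1-s+s\lambda$ is a unit of $D\hot_EA$.
\end{lem}
\begin{proof}
We may replace $D$ by its residue fields. In each of them the polynomial has at most one root $z$, and $z\ne0,1$. Suppose $|z|\le1$. By (I5) there is $a\in\Qbar_p$ with $|z-a|<\min(|z|,|z-1|)$. Remove from the closed unit disc the open disc of this radius about $a$, and its conjugates. What remains is connected and contains $0$ and $1$.
\end{proof}

\begin{lem}\label{lem:class}
Each admissible pair over a finite extension of $E$ has a class for $\approx$, equal to the class of $\ker T_{b,h}$ when $h$ is algebraic. The class is constant along an admissible pair over a connected reduced affinoid, and it depends only on $b$ and the lattice.
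\end{lem}
\begin{proof}
The target of $T_{b,h}$ is orthonormalizable over $A$, so a surjective $T_{b,h}$ has a bounded section. Hence admissibility is open in $h$, and the kernel commutes with specialization. If $h$ is algebraic, $T_{b,h}$ commutes with some $G_{K'}$. Its kernel is then, locally on $\operatorname{Sp}A$, a family of crystalline representations of weights $-\mu$.

Over a field, choose an algebraic $h'$ near $h$, using (I5), and take the class of $\ker T_{b,h'}$. Two choices are joined by the admissible segment $h'+s(h''-h')$, $|s|\le1$. Over a connected affinoid, a single algebraic approximation of $h$ computes the classes at any two given points, so they agree. Finally, let $h_0,h_1$ give the same lattice. So does $(1-s)h_0+sh_1$ where it is invertible, and we apply Lemma~\ref{lem:shrink} to the eigenvalues of $h_0^{-1}h_1$ modulo $t$.
\end{proof}

\subsection{Moves in rank two}
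Let $(b,h)$ be admissible over $E$. A complete flag of $V$ saturates to a flag $(\cE_i)$ of $\cE$. It is \emph{adapted} if at each $\xi$ the completed stalk of $\cE$ has a basis $(e_i)$, compatible with the flag, in which the lattice is spanned by vectors $t^{a_{\xi,i}}e_i$. Then $\deg\cE_i/\cE_{i-1}=\sum_\xi a_{\xi,i}$.

Adapted flags exist. Indeed, write the lattice as the span of $f_i=t^{\mu_i}e_i$ with $\mu_i$ increasing. The $E$-rational flags are Zariski dense, so one of them has, at every $\xi$, a basis of the form $f_i+\sum_{j>i}c_{ij}f_j$. These vectors are $t^{\mu_i}$ times a basis of $\cE$.

Fix an adapted flag and an index $i$, and put $\cW=\cE_{i+1}/\cE_{i-1}$. Write its two exponents at $\xi$ as $a_\xi<a_\xi+c_\xi$. The bundle $\cW'=t^a\cW$ contains a trivial bundle of rank two, so its slopes are non-negative, and its degree is $\sum c_\xi$. After enlarging $E$, which subdivides the points $\xi$, we can therefore write $\cW'=L\oplus L'$ and find a set $\Sigma$ of points with $\deg L=\sum_{\xi\in\Sigma}c_\xi$.

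\begin{lem}\label{lem:move}
For any such $L,L',\Sigma$ there is an admissible pair $(b,h')$ of the same class with the following properties. Its lattice in $\cW'$ is $t^cL\oplus L'$ on $\Sigma$ and $L\oplus t^cL'$ off $\Sigma$. The flag obtained by replacing $\cE_i$ with the preimage of $t^{-a}L$ is adapted.
\end{lem}
\begin{proof}
A general section $v_0$ of the trivial subbundle of $\cW'$ vanishes nowhere in $\cW'$, and the old lattice is spanned by $v_0$ and $t^c\cW'$. The bundles $L,L'$ have sections with divisors $\sum_{\Sigma}c_\xi\xi$ and $\sum_{\xi\notin\Sigma}c_\xi\xi$. Their sum $v_1$ vanishes nowhere, and the new lattice is spanned by $v_1$ and $t^c\cW'$. If $v_0\wedge v_1=0$, the lattices agree. Otherwise put $v_s=(1-s)v_0+sv_1$ and $M=\det\cW'$, and let $Z$ be the divisor of $v_0\wedge v_1$.

Let $\mathcal T$ be the cokernel of $(v_0,v_1)\colon\cO_{X_E}^2\to\cW'$. There are exact sequences of Banach spaces
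\[
0\to E^2\to H^0(\cW')\to\mathcal T\to0,\qquad0\to E\to H^0(M)\to M|_Z\to0.
\]
Wedging with $v_s$ maps the first to the second. On the left it is $(y_0,y_1)\mapsto(1-s)y_1-sy_0$. On the right, $v_0$ and $v_1$ each give an isomorphism, so $v_s$ gives $1-s+s\lambda$ times an isomorphism, with $\lambda\in\cO_Z^\times$. Over an affinoid $A$ as in Lemma~\ref{lem:shrink}, the map $H^0(\cW')\hot_EA\to H^0(M)\hot_EA$ is therefore onto, with kernel free of rank one. The same is true of $H^0(M)\hot_EA\to(M/t^cM)\hot_EA$, because $t^cM$ is trivial.

Choose $w\in\cW'/t^k$ such that $v_0\wedge w$ and $v_1\wedge w$ are units. By Lemma~\ref{lem:shrink} we may assume that $v_s\wedge w$ is a unit. Let $g_s$ send $v_0$ to $v_s$ and fix $w$. Let it act on $\cE/t^k$ through $e_i,e_{i+1}$, fixing the other $e_j$. Filter $T_{b,g_sh}$ by $\cE_{i-1}\subset\cE_{i+1}$. The outer graded pieces do not depend on $s$. The middle one is onto with kernel of rank two, by the last paragraph and $H^1(\cW')=0$. So $(b,g_sh)$ is admissible, and we take $h'=g_1h$.
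\end{proof}

\begin{lem}\label{lem:slope}
Let $n=2$. All admissible pairs with $b$ diagonal and with slopes strictly between the Hodge slopes have the same class.
\end{lem}
\begin{proof}
Twist so that $\mu=(0,c)$, and let $D$ be the mean of the $c_\xi$. Then $b=\mathrm{diag}(\alpha^{-1},\beta^{-1})$ with $v(\alpha)+v(\beta)=D$, where $v(p)=1$. By Lemma~\ref{lem:move} the class contains a sum of two characters whose weights are given by $\Sigma$. So it depends only on $a=v(\alpha)\in(0,D)$. It suffices to show that it is constant near each real $a_0\in(0,D)$.

Choose a rational $e>0$ and a closed interval $J$ around $a_0$, with rational endpoints, on which $(D-a)/a\notin ep^{\Z}$. Let $A$ be the ring of the annulus $v(\alpha)\in J$, and keep $\alpha\beta$ constant. For a pseudo-uniformizer $z$ of $\mathbf C_p^\flat$ put
\[
f_1=\sum_{j\in\Z}\alpha^j[z^{p^{-j}}],\qquad f_2=\sum_{j\in\Z}\beta^j[z^{ep^{-j}}].
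\]
These converge in $\mathsf B\hot A$, and $f=(f_1,f_2)$ satisfies $b\varphi(f)=f$. At a Berkovich point, $f_1$ can vanish only if two consecutive terms have the same valuation, which means $a\in(1-p^{-1})v([z])p^\Z$. Likewise $f_2$ can vanish only if $D-a\in e(1-p^{-1})v([z])p^\Z$. So they have no common zero, and $f$ is the first column of an invertible matrix $h$. Now $T_{b,h}$ is an extension of two constant operators, attached to the trivial bundle spanned by $f$ and to the modification of $\det\cE$ by $t^c$. Both are onto with kernel of rank one. Hence $(b,h)$ is admissible over the annulus.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conn}]
After extracting $f$-th roots of the eigenvalues of $\Phi$, the representation $x$ comes from an admissible pair with $b$ diagonal. For an adapted flag put $d_i=\deg(\cE_i/\cE_{i-1})/[E:\Q_p]$. The sum $\sum_i(d_1+\dots+d_i)$ is bounded in terms of $b$. Among all pairs with this $b$ and this class, over all $E$, choose one with an adapted flag for which the sum is within $\epsilon$ of its supremum. Lemma~\ref{lem:move}, with $\deg L\ge\deg L'$, gives $d_{i+1}\le d_i+2\epsilon$.

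The Harder--Narasimhan polygon of $\cE$ lies between the polygon of $(d_i)$ and that of its decreasing rearrangement. So the $d_i$ are within $O(\epsilon)$ of the slopes of $\cE$, which are distinct. For small $\epsilon$ they decrease strictly, and the flag is the Harder--Narasimhan flag. This is a coordinate flag for $b$. The lattice is thus $ut^a$ with $u$ upper triangular. Multiplying the off-diagonal entries of $u$ by $s$ preserves admissibility, since it leaves the graded pieces unchanged. Hence $x\approx\chi_1\oplus\dots\oplus\chi_n$, with the same slopes. The same holds for $y$.

Join $i$ and $j$ if each of $\chi_i,\chi_j$ has the larger weight at some embedding. This is the incomparability graph of a partial order, so its connected components are totally ordered. If there were several, the lowest would carry the lowest weights at every embedding, and the polygons would meet. So the graph is connected. By Lemma~\ref{lem:slope} we may exchange the weights of two joined characters at any set of embeddings, provided that they stay joined.

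Pass to a quadratic extension, and divide its embeddings into two halves, each mapping bijectively to the former embeddings. Exchanges on the second half preserve all the edges witnessed by the first, and the corresponding transpositions generate $S_n$. So we can make the distribution of weights agree with that for $y$ on the second half. That half now witnesses the connected graph of $y$, and we correct the first half in the same way.
\end{proof}

\section{Trianguline chains}\label{sec:tri}
Call a semistable $x$ \emph{generic} if the following holds over every finite extension of $K$: the eigenvalues of $\Phi$ are distinct, and $N$ is non-zero on the $\alpha$-eigenline whenever $\alpha/q$ is an eigenvalue. A \emph{refinement} is a complete flag stable under $\Phi$ and $N$. It is \emph{non-critical} if it is in general position with respect to the Hodge filtration at each embedding. It then defines a triangulation whose parameter $\delta$ has increasing weights, and we identify it with $\delta$.

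Call $x$ \emph{good} if it is generic and all its refinements are non-critical. By (I4), generic points are smooth, and the points that are not good lie in countably many nowhere dense analytic subsets. So good points are dense in every semistable component.

\begin{lem}\label{lem:tri}
Let $x$ be generic and $\delta$ a non-critical refinement. Then $(x,\delta)$ is a smooth point of $\Xt$. Near it, $\Xt$ consists of all triangulated pairs and is smooth over weight space. If $x$ is good, its refinements give all the points of $\Xt$ above $x$.
\end{lem}
\begin{proof}
Let $D$ be the universal $(\varphi,\Gamma)$-module. The space $H^0(D_x(\delta_1^{-1}))$ is a line. By (I6), near $(x,\delta)$ the cohomology of $D(\delta_1^{-1})$ is computed by a free complex whose first term has rank one. On the zero locus of the first differential we get a submodule of $D$ of rank one, saturated near the point. Pass to the quotient and repeat. This gives a germ $U$ whose points are the triangulated pairs, and whose completion represents the framed triangulated deformations.

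Let $\mathfrak b\subset\operatorname{End}D_x$ preserve the flag. By duality, $H^2(\mathfrak b)$ is a quotient of $D_{\mathrm{st}}(\mathfrak b)/(N,p\varphi-1)$. This is zero: the part where $p\varphi=1$ is spanned by the components of $N$, and these are commutators of $N$ with diagonal matrices. So $U$ is smooth of dimension $n^2+[K:\Q_p]n(n+1)/2$. Triangulated deformations with constant increasing weights are de Rham, hence semistable (compare \cite[\S\S2.3--2.5]{BC}). By (I4) the fibre of the weight map is smooth of codimension $n[K:\Q_p]$, so that map is smooth. Regular parameters are therefore dense in $U$, and $U=\Xt$ near the point by (I6).

Let $x$ be good and $(x,\delta')\in\Xt$. By semicontinuity $H^0(D_x(\delta_1'^{-1}))\ne0$. The saturation of the resulting submodule has the lowest weights, by non-criticality. The weights of $\delta_1'$ are at most these, and they occur among the weights of $x$. So the submodule is saturated. It spreads over a neighbourhood in $\Xt$ as above, and induction applies to the quotient.
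\end{proof}

A \emph{chain} is a finite sequence of pairs $(x,\delta)$ as in Lemma~\ref{lem:tri}, over finite extensions of $K$, in which consecutive pairs satisfy one of the following:
\begin{enumerate}
\item[(T)] they lie in a family of triangulated pairs over an irreducible affinoid;
\item[(C)] the two representations are good, crystalline, and related by $\approx$.
\end{enumerate}
Chains restrict to finite extensions. Over any large enough extension, the ends of a step (T) lie on one irreducible component of $\Xt$, by Lemma~\ref{lem:tri}. Let $\lambda_0$ correspond to the weights $0,2,\dots,2n-2$ at each embedding.

\begin{prop}\label{prop:chain}
Every pair $(x,\delta)$ with $x$ good is joined by a chain to a good ordinary crystalline representation of weight $\lambda_0$, with its ordinary refinement.
\end{prop}
\begin{proof}
Take a small ball around $(x,\delta)$ in $\Xt$ on which the valuations of the $\delta_i(\varpi_K)$ are constant. It has points of every integral weight sufficiently close to that of $x$. If the gaps of that weight are large, the Frobenius slopes are far apart. The fibre is then crystalline and contains good points. So we may assume that $x$ is crystalline.

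Let $x,y$ be good and crystalline of the same weight. Use (C) to pass to refinements in which the slopes do not increase. The mean of the $i$ largest Newton slopes exceeds the mean of the $i$ smallest Hodge slopes, so $v((\delta_1\cdots\delta_i)(\varpi_K))>0$ for $0<i<n$. Move both pairs, as above, to good points of a common weight with large gaps. There the slopes of the refinement increase strictly, and these same positive valuations measure the distance between the two polygons. Proposition~\ref{prop:conn} joins the two points.

It remains to change the weight once. Take generic sums of crystalline characters, with weights increasing at every embedding, one of the weight of $x$ and one of weight $\lambda_0$. On an open subgroup the ratios of the corresponding characters are $\exp\psi_i$, and the twists by $\exp(s\psi_i)$ give a step (T). Near each end, in the same weight, there are good ordinary points.
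\end{proof}

We do not know in advance that the given automorphic lift is a smooth point. The next lemma deals with this.

\begin{lem}\label{lem:branch}
Let $x$ be de Rham. There are finitely many semistable families through $x$, over irreducible affinoids, each containing a good point, with the following property. Over any large enough finite extension, every semistable component through $x$ contains one of them.
\end{lem}
\begin{proof}
Enlarge $K$ so that $x$ is semistable and no two distinct eigenvalues of $\Phi\oplus q\Phi$ have ratio a root of unity. By (I4), the branches at $x$ correspond to those of $\{N\Phi=q\Phi N\}$. Take one family for each branch. A base change of residue degree $m$ induces $(\Phi,N)\mapsto(\Phi^m,N)$. A single locally defined $m$-th root recovers both $\Phi$ from $\Phi^m$ and $q\Phi$ from $(q\Phi)^m$. So this map is an isomorphism of germs, and no new branch appears.
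\end{proof}

\section{Taylor--Wiles primes without adequacy}\label{sec:TW}
Until Section~\ref{sec:proof}, $(F,S)$ is prepared, and $\rb$ satisfies (2), is unramified outside $S$ and is trivial at the places of $S$. If $p=2$ we assume $\sqrt{-1}\in F$. Then $F_\infty=F(\zeta_{p^\infty})$ is procyclic over $F$. Regular elements have order prime to $p$, so $\rb(G_{F_\infty})=\rb(G_{F(\zeta_p)})$. Let $\mu_F$ be the group of $p$-power roots of unity in $F$. Let $\Rl$ be the completed tensor product of the unrestricted lifting rings at $S$.

A \emph{system} $Q$ of size $u$ is a sequence of ordered sets $Q_N$ of $u$ places. These have degree one and distinct residue characteristics, prime to $S$ and unramified in $F$. For $v\in Q_N$ we require that $q_v\equiv1\bmod p^N|\mu_F|$ and that $\rb(\mathrm{Frob}_v)$ be regular, and we order its eigenvalues. Every lift at such a $v$ is a sum of $n$ tame characters.

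Let $R_N$ be the $S$-framed ring of deformations unramified outside $S\cup Q_N$, with inertia at $Q_N$ of order dividing $p^N$. These rings have bounded embedding dimension. Fix a non-principal ultrafilter on the indices $N$, and let $\cR=\cR_Q$ be the inverse limit over $j$ of the ultraproducts of the $R_N/\fm^j$. It carries a representation of $\Gamma=\prod_NG_F$. If $Q\subset Q'$, then $\cR_Q$ is a quotient of $\cR_{Q'}$ by $n(u'-u)$ elements. Put
\[
g=nu-n^2[F^+:\Q].
\]

\begin{prop}\label{prop:TW}
There is a system $Q$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cR$ is a finite algebra over $R_\infty=\Rl[[x_1,\dots,x_g]]$;
\item for each point $\Rl\to\cO'$, with $\cO'$ the integers of a finite extension of $E$, the scheme $\Spec(\cR\otimes_{\Rl}\cO')$ is irreducible if it has dimension $g+1$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathrm{Bad}_Q\subset\Spec\cR_Q$ be the closed set where the module of continuous differentials over $\Rl$ has fibre of dimension greater than $g$.

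\emph{Tangent spaces.} Let $y\colon\cR\to\cO_L$ be a one-dimensional point, where $L$ is a local field of either characteristic, with uniformizer $\pi_L$. For each $j$ and most $N$, it gives a representation $\rho_{N,j}$ of $G_F$ over $\cO_L/\pi_L^j$. Let $Z_{N,j}$ be the module of cocycles $G_{F,S\cup Q_N}\to\ad\rho_{N,j}(1)$ whose classes are trivial at $Q_N$. By the Greenberg--Wiles formula, the derivations of $R_N$ over $\Rl$ into $\cO_L/\pi_L^j$ have length
\[
jg+\operatorname{length}Z_{N,j}-jn^2 .
\]
Passing to the limit in $N$ and then in $j$, and inverting $\pi_L$, gives a finite-dimensional space $Z_y$ of cocycles of $\Gamma$. So $y\in\mathrm{Bad}_Q$ if and only if $\dim Z_y>n^2$.

Enlarging $Q$ can only shrink $Z_y$. Put $\Gamma_0=\prod_NG_{F_\infty}$, and let $H\subset\Gamma_0$ be the kernel of the residual representation. If $\sigma\in\Gamma_0$ has regular reduction, Chebotarev's theorem gives a sequence of new places whose Frobenius elements approximate $\sigma$. Adding it imposes
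\begin{equation}\label{eq:cond}
c(\sigma)\in(\sigma-1)\ad\rho_y .
\end{equation}

\emph{If $\rho_y|_H$ is absolutely irreducible, finitely many such sequences remove $y$ from the bad set.} Let $c\in Z_y$ satisfy \eqref{eq:cond} for all these $\sigma$, and fix one of them, $\sigma_0$. Put $\rho'=(1+\epsilon c)\rho_y$ on $\Gamma_0$, with $\epsilon^2=0$. The $L$-span $A$ of $\rho'(H)$ maps onto $M_n(L)$, with kernel $0$ or $\epsilon M_n(L)$. By \eqref{eq:cond} on $\sigma_0H$ we have $\tr(\rho'(\sigma_0)A)\subset L$, so the kernel is $0$. Derivations of $M_n(L)$ are inner, so after subtracting a coboundary $c$ vanishes on $H$. Since $H$ is normal in $\Gamma$, the values of $c$ are then scalar.

A scalar in $(\sigma-1)\ad\rho_y$ is zero, because $\rho_y(\sigma)$ is semisimple. By (2) the elements $\sigma$ generate $\Gamma_0/H$, so $c$ vanishes on $\Gamma_0$. It is now a limit of scalar cocycles of the procyclic group $\mathrm{Gal}(F_\infty/F)$. These span at most a line, which contains the coboundaries of scalars. So the cocycles considered form a space of dimension at most $(n^2-1)+1$.

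\emph{The locus where $H$ is reducible.} Let $D_0=\dim\cR_\emptyset$ and $k=D_0+n^2[F^+:\Q]+2$. Start with a system having, for each regular $h\in\rb(G_{F_\infty})$, $k$ sequences with residual Frobenius $h$. Let $Y\subset\Spec\cR_Q$ be the closed set where, for some $h$, the generator of inertia has a repeated eigenvalue at each of these $k$ sequences. On a component of $Y$, $nu-k$ equations suffice to kill all the inertia. Hence $\dim Y\le D_0+nu-k$.

Let $y\notin Y$. For each $h$, some Frobenius element lifting $h$ commutes with a regular element of inertia, so it is a polynomial in that element. Inertia lies in $H$. A subspace stable under $H$ is therefore stable under lifts of all the $h$, and by (2) it is zero or everything. By Noetherian induction we find $Q'\supset Q$ with $\mathrm{Bad}_{Q'}\cap\Spec\cR_Q\subset Y$. Then $\dim\mathrm{Bad}_{Q'}\le\dim Y+n(u'-u)$. Renaming $Q'$ as $Q$, we have
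\[
\dim\mathrm{Bad}_Q\le g-2 .
\]

\emph{Conclusion.} The local rings at $Q_N$ become formally smooth in the limit. The usual obstruction argument \cite[\S2.2]{CHT} therefore presents $\cR$ over $\Rl$ with $g+h^1-h^0$ variables and $h^1$ relations. Here $h^1$ is the dimension of the residual dual Selmer group, and $h^0=\dim H^0(F,\ad\rb(1))\le1$.

Outside $\mathrm{Bad}_Q$ the Jacobian of the relations has corank at most $g$. So the closed fibre of $\cR$ over $\Rl$ has dimension at most $g$, which gives (i). For the same reason, $\cR\otimes_{\Rl}\cO'$ is regular at each point outside $\mathrm{Bad}_Q$ of a component of dimension $g+1$. If there were other components, (I7) would make them meet this one in dimension at least $g-1$, hence at a regular point. This proves (ii).
\end{proof}

Fix such a system. Let $\fX\to\fX_{\mathrm{loc}}$ be the rigid generic fibres of $\cR$ and $\Rl$.

\begin{cor}\label{cor:irr}
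Let $B\to\fX_{\mathrm{loc}}$ be a morphism from an irreducible rigid space. A closed analytic subset of $\fX_B=\fX\times_{\fX_{\mathrm{loc}}}B$ of dimension $\dim B+g$ is all of $\fX_B$, and it maps onto $B$.
\end{cor}
\begin{proof}
By (i) it maps onto the product of $B$ with the open $g$-dimensional disc. So it meets each fibre in dimension $g$. The fibres are then irreducible by (ii) and \cite[Theorem 2.3.1]{Con}.
\end{proof}

\section{The patched complex}\label{sec:patch}
Let $\fm$ be the maximal ideal attached to $\rb$. The group $\mu_F$ acts trivially on every $X_K$.

\begin{lem}\label{lem:smith}
Let $K$ be a compact open subgroup containing $\mu_F$, and let $K'$ be a neat open normal subgroup. Then $R\Gamma(X_{K'},\F)_\fm$ is perfect over $\F[K/K'\mu_F]$.
\end{lem}
\begin{proof}
Otherwise, by Chouinard's theorem, it fails to be perfect over some elementary abelian $p$-subgroup $A\ne1$, which we take minimal. The Bockstein of each non-zero class in $H^1(A,\F_p)$ then acts bijectively on $H^*_A(X_{K'},\F)_\fm$ in large degrees. So this module survives inverting these classes. By the localization theorem, it becomes the $\fm$-part of $H^*(X_{K'}^A,\F)$ tensored with the localization of $H^*(A,\F)$. A Hecke correspondence acts here through its $A$-fixed sheets, since the other sheets contribute transfers from proper subgroups.

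The fixed locus is a finite union of locally symmetric spaces for the centralizers of finite $p$-groups $\widetilde A\subset\GL_n(F)$ with $\widetilde A/\mu_F=A$. Such a group is not central. Its Schur indices over $F$ are $1$, by Roquette's theorem, since $p$ is odd or $\sqrt{-1}\in F$. So its centralizer is $\prod_j\GL_{n_j}(F_j)$, with CM fields $F_j\subset F(\zeta_{p^b})$ for some $b\ge1$. Let $d_j$, a power of $p$, be the degree of the corresponding absolutely irreducible representations of $\widetilde A$.

Let $w$ be a place outside the level which splits in $F(\zeta_{p^b})$. The fixed sheets of $T_{w,i}$ are the $\widetilde A$-stable sublattices. Counting them shows that the Hecke polynomial at $w$ acts as $\prod_j\prod_{w'\mid w}P_{j,w'}(X^{d_j})$, where the $P_{j,w'}$ are the Hecke polynomials of the factors. In characteristic $p$, $P(X^{d_j})$ is the $d_j$-th power of a Frobenius twist of $P$. By (I1) and Chebotarev's theorem, $\rb|_{G_{F(\zeta_{p^b})}}$ has at least $\sum_jd_j[F_j:F]\ge2$ constituents. This contradicts (2).
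\end{proof}

Put $K_0=\prod_{v\mid p}\GL_n(\cO_{F_v})$, with Iwahori subgroup $I$, and let $R$ be the set of places of $S$ prime to $p$. Assume that $q_v-1$ is divisible by a large power of $p$ for $v\in R$. Choose distinct characters $\chi_{v,1},\dots,\chi_{v,n}$ of $k(v)^\times$, of $p$-power order and with product $1$.

The \emph{base level} is Iwahori at $R$ and maximal outside $S$. We twist the coefficients by $\theta\in\{1,\chi\}$, as in \cite[\S6.5]{ACC}. Let $R_v^\theta$ be the ring of lifts in which inertia has the characteristic polynomials of $\bigoplus_i\theta_{v,i}$. Let $S_\infty$ be the power series ring over $\cO$ in $nu$ diamond variables and $n^2|S|-1$ framing variables. Then
\begin{equation}\label{eq:d}
d:=\dim S_\infty-l_0-1=n^2|S|+n(n-1)[F^+:\Q]+g .
\end{equation}

\begin{prop}\label{prop:patch}
There are a commutative $S_\infty$-algebra $\T$, a surjection $\T\to\cR$, and perfect complexes $P^\theta$ over $S_\infty[[K_0/\mu_F]]$ with the following properties. Write $P^\theta(V)=P^\theta\hot_{\cO[[I/\mu_F]]}V$.
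\begin{enumerate}[label=\textup{(\alph*)}]
\item The algebra $\T$ and the Iwahori double coset operators at $p$ act up to homotopy, with their usual relations. So do those at $R$ when $\theta=1$. The kernel of $\T\to\cR$ acts nilpotently.
\item $P^\theta\otimes_{S_\infty}\cO$ computes the $\fm$-part of the equivariant cohomology at base level. Also $P^1/\varpi\simeq P^\chi/\varpi$, compatibly with $\T$ and the operators at $p$.
\item Supports lie over $R_v^\theta$ for $v\in R$. The support of $P^\theta\otimes_{K_0/\mu_F}V_\lambda/\varpi$ lies over the crystalline rings of weight $\lambda$.
\item Let $\lambda$ be trivial on $\mu_F$. The support of $P^\theta(V_\lambda)[1/p]$ is semistable of weight $\lambda$. At each of its points, the central character of the Iwahori--Hecke algebra at $v\mid p$ is given by the eigenvalues of $\Phi$. The analogue holds at $v\in R$ if $\theta=1$.
\end{enumerate}
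\end{prop}
\begin{proof}
At $v\in Q_N$ take the kernel of the map from the Iwahori subgroup to $(k(v)^\times/p^N)^n$. It contains $\mu_F$. Let $\Delta_N$ be the product of these quotients. Localize at $\fm$ and at the chosen ordering of the eigenvalues. By Lemma~\ref{lem:smith}, the cohomology of the tower at $p$ is computed by a minimal perfect complex $P_N^\theta$ over $\cO[\Delta_N][[K_0/\mu_F]]$, in degrees $[0,\dim X_K]$.

Its $\Delta_N$-coinvariants give the base level, even if $p\le n$. Indeed the Iwahori--Hecke algebra at $v$ is $\F[\Z^n\rtimes S_n]$ modulo $\varpi$, and the conjugates of the idempotent $e$ of the chosen ordering are orthogonal. Consider restriction followed by $e$, and the trace. Their two composites are $\sum_wwew^{-1}=1$ and $e(\sum_ww)e=e$ modulo $\varpi$, so both maps are isomorphisms. In particular the ranks of the $P_N^\theta$ are independent of $N$.

The differentials and the Hecke operators away from $p$ are matrices over a compact ring. A double coset $I\gamma I$ acts by a matrix over $\cO[\Delta_N][[I\gamma I/\mu_F]]$, independent of $V$. The relations are witnessed by homotopies of the same kind, with supports independent of $N$. Take the limits of all these matrices along the ultrafilter, and adjoin the framing variables. Let $\T$ be the product over $N$ of the abstract Hecke algebras over $S_\infty$ away from $S\cup Q_N$. It maps onto $\cR$ because traces generate the unframed deformation rings. This gives the actions and (b).

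The remaining assertions say that certain elements act nilpotently. At neat level this follows from (I1) and (I2), with exponents independent of $N$. For (d) we use that $\operatorname{Ind}_I^{K_0}E$ is a sum of types $\sigma(\tau)$ with trivial inertial action. The Hochschild--Serre spectral sequence passes from neat level to ours. A map which vanishes on the cohomology of a complex of bounded length has a bounded power which is null-homotopic. So the exponents stay bounded on all finite quotients, and the assertions pass to the limit.
\end{proof}

\begin{lem}\label{lem:noether}
For every finite $\F[K_0/\mu_F]$-module $\sigma$, the support of $P^\theta\otimes_{K_0/\mu_F}\sigma$ has dimension at most $d$. Hence $P^\theta$ is perfect over $S'[[K_0/\mu_F]]$ for a subring $S'=\cO[[y_1,\dots,y_d]]$ of $S_\infty$.
\end{lem}
\begin{proof}
For $\sigma=V_\lambda/\varpi$ use Propositions~\ref{prop:patch}(c) and~\ref{prop:TW}(i), formula \eqref{eq:d}, and $\dim R_v^\theta/\varpi=n^2$ (Lemma~\ref{lem:taylor} below). Induction on highest weights gives the bound for the irreducible algebraic representations. These include all Serre weights, so the bound holds for all $\sigma$. Choose coordinates on $S_\infty$ such that the cohomology for the finitely many Serre weights is finite over $S'$. The minimal complex over $S'[[K_0/\mu_F]]$ then has finite rank.
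\end{proof}

\section{Multiplicities}\label{sec:mult}
All weights in this section are trivial on $\mu_F$. The letter $\cN$ denotes a product, over $v\in R$, of components of the generic fibres of the $R^1_v$. The \emph{multiplicity} of a component in a graded module is the alternating sum of the lengths at its generic point. For a product $C$ of semistable components of weight $\lambda$ at $p$, let $m(C,\cN)$ be the multiplicity of $\fX_{C\times\cN}$ in $H^*(P^1(V_\lambda))[1/p]$. By \eqref{eq:d} and Corollary~\ref{cor:irr}, either $\fX_{C\times\cN}$ is irreducible of dimension $d$, or it has smaller dimension. In the second case we put $m(C,\cN)=0$.

\subsection{The eigenvariety}
Let $\cW$ be weight space and $B$ the generic fibre of $S'$. Evaluate $P^1$, as a complex over $S'$, on the modules $\mathcal A_\kappa$ of analytic induction from the Borel subgroup to $I$. Over affinoids of $B\times\cW$ we get complexes of Banach modules with a compact operator. Their slope parts are finite projective complexes, on which $\T$ and the operators $U_{v,i}$ act up to homotopy. The usual gluing \cite[\S\S3--4]{Han} gives a graded coherent sheaf $\mathcal H^*$, whose support is locally finite over $B\times\cW$.

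We write the points of the support as $(z,\delta)$, with $z\in\fX$ and $\delta$ a tuple of characters of the $F_v^\times$. The dictionary is the standard one \cite{BHS}. In a dominant weight $\lambda$, the $\delta_{v,i}$ are crystalline, their weights are those attached to $\lambda$ in increasing order, and their Frobenius eigenvalues are those of the Bernstein operators. The slope of the normalized $U_{v,i}$ is the valuation of $(\delta_{v,1}\cdots\delta_{v,i})(\varpi_v)$.

Let $e(z,\delta)$ be the Euler characteristic of the generalized $(z,\delta)$-eigenspace in the derived fibre at the corresponding point of $B\times\cW$. Complete at that point and split off the eigenspace. The Euler characteristic of a perfect complex is the same at the closed and generic points, so
\begin{equation}\label{eq:e}
e(z,\delta)=\sum_{\widetilde Z\ni(z,\delta)}m(\widetilde Z)\deg_{(z,\delta)}(\widetilde Z).
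\end{equation}
The sum is over the components of the support of dimension $d+\dim\cW$. Here $m(\widetilde Z)$ is the multiplicity in $\mathcal H^*$, and the local degree over $B\times\cW$ is positive.

Define $e^{\mathrm{cl}}(z,\delta)$ in the same way from $P^1(V_\lambda)$. The analogue of \eqref{eq:e} over $B$ holds for it. The locally analytic BGG resolution \cite[\S3.3]{Urb} gives
\begin{equation}\label{eq:BGG}
e^{\mathrm{cl}}(z,\delta)=\sum_w(-1)^{\ell(w)}e(z,\delta^w),
\end{equation}
where $\delta^w$ has the weights of $\delta$ permuted by $w$. It also shows that points of small slope are classical.

Let $\widetilde Z$ be a component as in \eqref{eq:e} through a point of algebraic weight. Locally it is finite and surjective over $B\times\cW$. So its points of bounded slope and dominant weight with large gaps are Zariski dense. By Proposition~\ref{prop:patch}(d) these points are semistable, with the Frobenius eigenvalues of $\delta$. As the slopes are small, they are crystalline and $\delta$ is a non-critical refinement. Hence $\widetilde Z$ lies over $\prod_{v\mid p}\Xt$. By its dimension and Corollary~\ref{cor:irr}, if it passes over a tuple of points as in Lemma~\ref{lem:tri}, it is the whole of $\fX_{Z\times\cN}$. Here $Z$ is the unique component through that tuple, and $\cN$ is some component at $R$.

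Call a tuple $(x,\delta)=(x_v,\delta_v)_{v\mid p}$ as in Lemma~\ref{lem:tri} \emph{$\cN$-active} if $\fX_{Z\times\cN}$ is such a component and has non-zero multiplicity.

\begin{prop}\label{prop:active}
Let $x$ be a tuple of good points, and let $C$ be the semistable component through $x$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $m(C,\cN)\ne0$, some refinement of $x$ is $\cN$-active.
\item If some refinement is $\cN$-active, then $\fX_{C\times\cN}$ lies in the support of $P^1(V_\lambda)$.
\item If $x$ is crystalline, any given refinement is $\cN$-active if and only if $m(C,\cN)\ne0$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $z$ above $x$ and above a point of $\cN$ lying on no other component. Such a $z$ exists under each of the hypotheses, by Corollary~\ref{cor:irr}. By Lemma~\ref{lem:tri}, the terms of \eqref{eq:BGG} with $w\ne1$ vanish. So $e^{\mathrm{cl}}(z,\delta)\ne0$ if and only if $\delta$ is an $\cN$-active refinement. Also $\sum_\delta e^{\mathrm{cl}}(z,\delta)$ is a positive multiple of $m(C,\cN)$, which gives (i).

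If $e^{\mathrm{cl}}(z,\delta)\ne0$, a component of dimension $d$ of the support passes through $z$. It is $\fX_{C\times\cN}$ by Corollary~\ref{cor:irr}, which gives (ii).

In case (iii) the eigenvalues of $\Phi$ have no ratio $1$ or $q^{\pm1}$. So there is a single simple module of the Iwahori--Hecke algebra with this central character, and it contains each ordering once. Therefore $e^{\mathrm{cl}}(z,\delta)$ is independent of $\delta$.
\end{proof}

Thus activity is preserved when all the places above $p$ make a step (T), or all make a step (C), provided that the steps are defined over the $F_v$ with trivial reduction.

\subsection{The places away from $p$}
The following is Taylor's lemma \cite[Proposition 3.1]{Tay}. We recall the argument, since we need it for $p\le n$.

\begin{lem}\label{lem:taylor}
The components $\overline\cN_\nu$ of $R_v^1/\varpi=R_v^\chi/\varpi$ have dimension $n^2$ and are indexed by the partitions $\nu$ of $n$. For each $\nu$, $R^1_v$ has one flat component of generic Jordan type $\nu$, and the support of its special fibre is $\overline\cN_\nu$. The ring $R_v^\chi$ is irreducible of dimension $n^2+1$.
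\end{lem}
\begin{proof}
Write the relation as $\phi\sigma\phi^{-1}=\sigma^q$. Modulo $\varpi$ it says that $\phi$ commutes with the unipotent matrix $\sigma$. The closure of the locus of type $\nu$ is an irreducible cone of dimension $n^2$, so it stays irreducible after completion at its vertex.

Suppose a flat component of $R^1_v$ of type $\nu$ contains $\overline\cN_{\nu'}$. Then $\nu'\le\nu$ by semicontinuity. Also $\nu$ refines $\nu'$, because the eigenvalues of $\phi$ form $q$-strings of lengths $\nu_i$. So $\nu'=\nu$. The locus of constant type $\nu$ is smooth over $\cO$, which gives existence and uniqueness.

Over $R_v^\chi$ we have $\sigma^{q-1}=1$. So this ring is cut out by $n$ equations in the commuting scheme, which is irreducible of dimension $n^2+n+1$. Hence all its components are flat. Its generic fibre is smooth. It is also connected: triangularize a point integrally, contract it to its diagonal, and vary the unramified characters.
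\end{proof}

The same contraction shows that the ordinary crystalline lifts of weight $\lambda_0$ of the trivial representation lie on one component. Let $C_0$ be the product of these components over $v\mid p$.

\begin{prop}\label{prop:ihara}
The activity of a good ordinary tuple of weight $\lambda_0$, with its ordinary refinement, does not depend on $\cN$.
\end{prop}
\begin{proof}
Take the ordinary summand of $P^\theta(V_{\lambda_0})$. By Proposition~\ref{prop:patch}(d), its points in characteristic zero have equal Newton and Hodge polygons. As the gaps are $2$, they are crystalline and lie over $C_0$. Push its cycle of dimension $d+1$ forward to $\Spec R_\infty$. Omitting the variables $x_i$ from the notation, we get
\[
\sum_\cN a_\cN[C_0\times\cN]\quad\text{for }\theta=1,\qquad a\Bigl[C_0\times\prod_{v\in R}\Spec R_v^\chi\Bigr]\quad\text{for }\theta=\chi .
\]
By the proof of Proposition~\ref{prop:active}, the tuple is $\cN$-active if and only if $a_\cN\ne0$. By Lemma~\ref{lem:noether}, the specialization of each cycle is the cycle of dimension $d$ of the reduced complex. So the two specializations agree. By Lemma~\ref{lem:taylor}, the special fibres of the $C_0\times\cN$ have no component in common, and each lies in the special fibre on the right. Hence $a_\cN\ne0$ if and only if $a\ne0$.
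\end{proof}

\section{Proof of the theorems}\label{sec:proof}
\subsection*{Reduction}
Let $r=r_\iota(\pi)$ be an automorphic lift of $\rb$. It is de Rham by (I3). If $p=2$, adjoin $\sqrt{-1}$. This preserves the image, which has no quotient of order $2$. It also preserves decomposed genericity, since we may replace the Frobenius element at $l$ by its square. Fix a prime $l$ witnessing genericity. All further extensions will be soluble, CM, split above $l$, and linearly disjoint from the field cut out by $\rb$ and $\zeta_p$. So they preserve (2), and by (I3) it suffices to prove automorphy over them.

For each $v\mid p$, apply Lemma~\ref{lem:branch} to $r$ and to $\rho$. In each of the resulting families choose a good point. For each of its refinements choose a chain as in Proposition~\ref{prop:chain}. By inserting constant steps we give all the chains the same pattern of steps (T) and (C).

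These are finitely many local data. By \cite[Lemma 4.1.2]{CHT} we may extend $F$ so that they are all defined over the completions and Lemma~\ref{lem:branch} applies there. We may also assume that all the families are congruent to $1$ modulo $p^2$, as are the cyclotomic character and the restrictions to units of the parameters. In particular all weights are trivial on roots of unity. At a given place above $v$ we conjugate the data as required by the choice of decomposition group.

We arrange further that $\pi$ has Iwahori-fixed vectors everywhere. At the set $R$ of remaining bad places and their conjugates, we arrange that $\rb$ is trivial, that $\rho$ is unipotently ramified, and that $q_v-1$ is divisible by a large power of $p$. Finally we make $(F,S)$ prepared. For this, use a totally real cyclic extension of degree at least $4$ split above $p$, and then three imaginary quadratic fields, as in \cite[\S6.5]{ACC}. Sections~\ref{sec:TW}--\ref{sec:mult} now apply.

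\subsection*{A non-zero multiplicity}
The representation $r$ gives a point of $\cR$ above the augmentation ideal of $S_\infty$. Complete $P^1(V_{\lambda(r)})[1/p]$ at that ideal and take the summand at $r$. By (I3) it is non-zero and lies in $l_0+1$ consecutive degrees. Its support has codimension at least $l_0$ by \eqref{eq:d}. So (I7) gives $m(C,\cN)\ne0$ for some $C\times\cN$ through $r$.

\subsection*{Propagation}
By Lemma~\ref{lem:branch}, $C$ contains a tuple of the chosen good points. One of its refinements is $\cN$-active, by Proposition~\ref{prop:active}(i). Following the chains, a good ordinary tuple of weight $\lambda_0$ is $\cN$-active. By Propositions~\ref{prop:active}(iii) and~\ref{prop:ihara}, every such tuple is active for every $\cN$.

Now let $C'\times\cN'$ be any product of components through $\rho$. Follow the chains for $\rho$ backwards and apply Proposition~\ref{prop:active}(ii). We find that $\fX_{C'\times\cN'}$ lies in the support of $P^1(V_{\lambda(\rho)})$. It contains the point $\rho$, which lies above the augmentation ideal. By Nakayama's lemma the eigensystem of $\rho$ occurs in $H^*(X_K,V_{\lambda(\rho)})_\fm[1/p]$. So $\rho=r_\iota(\Pi)$ by (I3).

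\subsection*{Monodromy}
Let $\nu_v$ be the Jordan type of the monodromy of $\rho$ at $v\in S$. Choose $C'\times\cN'$ with these generic types. We use a standard fact about an irreducible Iwahori-spherical representation with monodromy of type $\nu'$ (see \cite{SZ}). If $\nu'\le\nu$, it has vectors fixed by the parahoric subgroup with block sizes $\nu^t$. If the representation is generic, the converse holds.

At a general point of $C'\times\cN'$, the Frobenius eigenvalues form unrelated strings with lengths the parts of $\nu_v$. So every simple Hecke module there has type at most $\nu_v$. The parahoric summand of $P^1(V_{\lambda(\rho)})[1/p]$ is therefore supported at that point, and hence at $\rho$. Thus the generic representation $\Pi_v$ has type at most $\nu_v$.

Among Weil--Deligne representations with a given semisimplification, the parameter of the generic representation is the unique one for which all powers of $N$ have maximal rank. These ranks are unchanged by base change. With (I3), this gives the compatibility at every finite place of the original field. Theorem~\ref{thm:main} is proved. \qed

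\begin{proof}[Proof of Theorem~\ref{thm:pot}]
Pass to a CM field as above. Apply (I8), avoiding the field cut out by $\rb$ and $\zeta_p$, and then Theorem~\ref{thm:main}. If $F$ is totally real, descend to the maximal totally real subfield by (I3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
We check (2). By Dickson's classification, $\rb(G_{F(\zeta_p)})$ is irreducible and has no quotient of order $p$. For $n=2$ it is therefore generated by regular elements.

Let $\widetilde F$ be the normal closure of $F$. The projective image of $G_{\widetilde F}$ is normal, and it is non-trivial in both cases. So it contains the simple socle. Consider the image of $G_{\widetilde F(\zeta_p)}$ in the product of the projective images of all the conjugates of $\rb$. The last term of its derived series is a product of non-abelian simple groups, and each projection is injective on one factor and trivial on the others. Choose in each factor a non-trivial element of order prime to $p$. A prime $l$ with this Frobenius element witnesses decomposed genericity.

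Finally, a representation that becomes Hilbert modular over a totally real extension is totally odd.
\end{proof}

\section{Remarks}
\begin{rem}[Relation with \cite{Die}]
Under the residual hypothesis of \cite{Die}, the group $\rb(G_{F(\zeta_p)})$ is generated by regular elements. Decomposed genericity holds by Corollary~\ref{cor:two} if the image is non-soluble. If the projective image is $A_4$ or $S_4$, it holds whenever $[\widetilde F(\zeta_p):\widetilde F]>4$: take $l$ of order greater than $4$ modulo $p$. Outside the remaining cases, Theorem~\ref{thm:main} contains the three main theorems of \cite{Die}, with potential modularity deleted.
\end{rem}

\begin{rem}[What is not covered]
The Fontaine--Mazur--Langlands conjecture predicts that irreducibility and (1) suffice for automorphy. We do not prove this. Hypothesis (3) is removed only potentially. Decomposed genericity is needed for (I2). The rest of (2) is used in Proposition~\ref{prop:TW} and Lemma~\ref{lem:smith}; it excludes reducible reductions, and also soluble images when $n=p=2$. Sections~\ref{sec:crys} and~\ref{sec:tri} use no residual hypothesis.
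\end{rem}

\begin{thebibliography}{BCGNT}
\footnotesize
\bibitem[ACC]{ACC} P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor, J. Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
\bibitem[AHTW]{AHTW} L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.
\bibitem[AKT]{AKT} P. Allen, C. Khare, J. Thorne, \emph{Modularity of $\GL_2(\F_p)$-representations over CM fields}, Camb. J. Math. 11 (2023).
\bibitem[BC]{BC} J. Bella\"iche, G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324.
\bibitem[BCGNT]{BCGNT} G. Boxer, F. Calegari, T. Gee, J. Newton, J. Thorne, \emph{The Ramanujan and Sato--Tate conjectures for Bianchi modular forms}, Forum Math. Pi 13 (2025).
\bibitem[BHS]{BHS} C. Breuil, E. Hellmann, B. Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).
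\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[BLL]{BLL} R. Bartlett, B. Le Hung, B. Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, arXiv:2604.17466.
\bibitem[CG]{CG} F. Calegari, D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
\bibitem[CHT]{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[CN]{CN} A. Caraiani, J. Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.
\bibitem[Col]{Col} P. Colmez, \emph{Les nombres alg\'ebriques sont denses dans $B_{\mathrm{dR}}^+$}, Ast\'erisque 223.
\bibitem[Con]{Con} B. Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier 49 (1999).
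\bibitem[Die]{Die} L. Dieulefait, \emph{How to facet a gemstone: from potential modularity to modularity lifting}, arXiv:2611.32569.
\bibitem[FF]{FF} L. Fargues, J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406.
\bibitem[Han]{Han} D. Hansen, \emph{Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality}, J. reine angew. Math. 730 (2017).
\bibitem[Hev]{Hev} B. Hevesi, \emph{Ordinary parts and local-global compatibility at $\ell=p$}, arXiv:2311.13514.
\bibitem[Jia]{Jia} Y. Jiang, \emph{Classicality for Hilbert modular forms}, arXiv:2605.18426; \emph{Fontaine operators and Vinberg semigroups}, arXiv:2611.35340.
\bibitem[Kis]{Kis} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem[KL]{KL} K. Kedlaya, R. Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque 371.
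\bibitem[KPX]{KPX} K. Kedlaya, J. Pottharst, L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
\bibitem[MF]{MF} L. Dieulefait, \emph{A modularity lifting theorem for crystalline representations of multiplicity-free weight}, arXiv:2612.01949.
\bibitem[MT]{MT} K. Miagkov, J. Thorne, \emph{Automorphy lifting with adequate image}, arXiv:2203.04520.
\bibitem[NT]{NT} J. Newton, J. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms}, Publ. Math. IH\'ES 134 (2021).
\bibitem[Qia]{Qia} L. Qian, \emph{Potential automorphy for $\GL_n$}, Invent. Math. 231 (2023); arXiv:2104.09761.
\bibitem[Sch]{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}.
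\bibitem[SW]{SW} C. Skinner, A. Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).
\bibitem[SZ]{SZ} P. Schneider, E.-W. Zink, \emph{$K$-types for the tempered components of a $p$-adic general linear group}, J. reine angew. Math. 517 (1999).
\bibitem[Tay]{Tay} R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations II}, Publ. Math. IH\'ES 108 (2008).
\bibitem[Tho26]{Tho26} J. Thorne, \emph{Towards the Fontaine--Mazur conjecture for $\GL(2)$}, arXiv:2608.07186.
\bibitem[TV]{TV} D. Treumann, A. Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).
\bibitem[Urb]{Urb} E. Urban, \emph{Eigenvarieties for reductive groups}, Ann. of Math. 174 (2011).
\bibitem[Var]{Var} I. Varma, \emph{Local-global compatibility for regular algebraic cuspidal automorphic representations when $\ell\ne p$}, Forum Math. Sigma 12 (2024).
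\end{thebibliography}
\end{document}
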